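\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newtheorem*{thmF}{Theorem F (Fusion on almost all $p$-groups)}
\newtheorem*{thmE}{Theorem E (Enumeration of $p$-groups)}
\newtheorem*{thmG}{Theorem G (Almost all finite groups are $2$-groups)}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ol}{\overline}

\begin{document}
\title[Fusion on almost all $p$-groups]{Almost all $p$-groups support only the trivial fusion system}
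\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost all groups of order $p^n$ support no saturated fusion system other than the trivial one. The proof rests on an asymptotic formula for the number of groups of order $p^n$: we show that almost all of them have a central elementary abelian Frattini subgroup, and that their automorphism groups are $p$-groups. As a consequence, almost all finite groups are $2$-groups.
\end{abstract}
\maketitle

\section{Introduction}

A recurring theme of local group theory is that the structure of a finite $p$-group $S$ can by itself rule out any fusion in $S$. The strongest conclusion of this kind is that the only saturated fusion system on $S$ is the trivial system $\CF_S(S)$. D\'iaz, Glesser, Park and Stancu \cite{DGPS} extended the transfer theorems of Tate and Yoshida to fusion systems, and their two theorems combine to give this conclusion whenever $\Aut(S)$ is a $p$-group and $C_p\wr C_p$ is not a quotient of $S$. One would like to know whether this is the typical situation among the groups of a given order.

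The question has been answered for a different way of counting, in which one fixes the length of the Frattini series or of the lower exponent-$p$ central series and lets the number of generators grow. In that setting Martin \cite{Martin} and Helleloid and Martin \cite{HM} showed that $\Aut(S)$ is almost always a $p$-group, and Henn and Priddy \cite{HP} showed that a finite group with Sylow subgroup $S$ is $p$-nilpotent for almost all $S$; see also \cite{Thevenaz}. The groups that dominate those counts have very few generators for their size, and they form a vanishing proportion of the groups of their order.

To count by order one has to know what a typical group of order $p^n$ looks like. Let $f(N)$ be the number of isomorphism classes of groups of order $N$. Higman \cite{Higman} constructed $p^{\frac{2}{27}n^3-O(n^2)}$ groups of order $p^n$, and Sims \cite{Sims} proved that $f(p^n)\leq p^{\frac{2}{27}n^3+O(n^{8/3})}$. The smallest error term that we know of in the literature is $O(n^{5/2})$, due to Newman and Seeley; see \cite[Chapter 5]{BNV}. It has been conjectured that the error is $O(n^2)$, that almost all $p$-groups have class two and have a $p$-group as automorphism group, and that almost all finite groups are nilpotent, indeed $2$-groups; see \cite[Chapter 22]{BNV} and \cite{Mann}. We prove all of these statements. The following invariant measures how far a $p$-group is from being one of Higman's.

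\begin{dfn}\label{dfn:excess}
Let $P$ be a finite $p$-group.
\begin{enumerate}
\item $Z_0(P)=\Omega_1(Z(P))\cap\Phi(P)$.
\item The \emph{excess} of $P$ is the integer $e$ such that $|\Phi(P):Z_0(P)|=p^e$.
\item $P$ has \emph{$\Phi$-class two} if its excess is zero, that is, if $\Phi(P)$ is central and elementary abelian.
\end{enumerate}
\end{dfn}

Our first result settles the question about fusion. Here and in Theorem E, the integer $n_0$ and the implied constants do not depend on $p$.

\begin{thmF}
There is an integer $n_0$ such that, for every prime $p$ and every $n\geq n_0$, all but at most $p^{-n^2/10}f(p^n)$ of the groups $S$ of order $p^n$ have the following properties.
\begin{enumerate}
\item $S$ has $\Phi$-class two.
\item $\Aut(S)$ is a $p$-group.
\item The only saturated fusion system on $S$ is $\CF_S(S)$.
\end{enumerate}
\end{thmF}

Part (3) applies both to the fusion systems of groups and to those of blocks.

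\begin{cor}\label{cor:blocks}
For $n\geq n_0$ and all but at most $p^{-n^2/10}f(p^n)$ of the groups $S$ of order $p^n$, every finite group with Sylow $p$-subgroup $S$ is $p$-nilpotent, and every block of a finite group with defect group $S$ is nilpotent.
\end{cor}

The main work lies in part (1), which yields the value of $f(p^n)$ up to a factor tending to $1$. Put
\[
\kappa_p=\prod_{i\geq1}(1-p^{-i}),\qquad \phi(d,m)=m\binom{d+1}{2}-m^2-d^2,
\]
and let $\phi_n=\phi(n-m,m)$ for $m=\lfloor n/3\rfloor+1$. Let $\gamma_n=1+p^{-3}$ if $n\equiv2\pmod 3$, and $\gamma_n=1$ otherwise.

\begin{thmE}
Let $p$ be a prime and let $n\geq n_0$.
\begin{enumerate}
\item At most $p^{-\frac29n^2+O(n)}f(p^n)$ groups of order $p^n$ do not have $\Phi$-class two.
\item $f(p^n)=\bigl(1+O(p^{-n/4})\bigr)\,\gamma_n\,\kappa_p^{-2}\,p^{\phi_n}$.
\end{enumerate}
In particular, $f(p^n)=p^{\frac{2}{27}n^3-\frac49n^2+O(n)}$.
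\end{thmE}

For the order $2^{10}$ the main term in (2) is about $5.15\cdot10^{10}$, while the true value is about $4.95\cdot10^{10}$ \cite{BEO}. Together with a theorem of Pyber \cite{Pyber}, our estimates also describe the typical finite group.

\begin{thmG}
For all sufficiently large $k$, the number of groups whose order is less than $2^{k+1}$ and different from $2^k$ is at most $2^{-k^2/5}f(2^k)$. Hence, as $N\to\infty$, the proportion of groups of order at most $N$ that are $2$-groups of $\Phi$-class two and of order $2^{\lfloor\log_2N\rfloor}$ tends to $1$.
\end{thmG}

Pyber's theorem depends on the classification of the finite simple groups. Theorems F and E do not.

The error term in the method of Sims comes from the roughly $\sqrt n$ elements that are needed to generate a subgroup containing $\Phi(P)$. Our starting point is that $2e$ elements suffice modulo $Z_0(P)$, where $e$ is the excess. After $e$ further elements are added, their commutators with the other generators determine each remaining commutator modulo $Z_0(P)$. An excess of $e$ therefore removes about $\frac29en^2$ free parameters and adds only $O(e^2n)$. This handles the groups in which $e/n$ is small, and a sharpened form of Sims's estimate handles the others.

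\textbf{Organization of the paper:} Section \ref{S:Sims} develops the form of Sims's estimate that we need. In Section \ref{S:excess} we count the groups of given excess, and in Section \ref{S:two} the groups of $\Phi$-class two. Theorems E and F and Corollary \ref{cor:blocks} are proved in Section \ref{S:main}, and Theorem G in Section \ref{S:all}. The appendix collects the facts about the lower exponent-$p$ central series that are used along the way.

\section{The Sims rank}\label{S:Sims}

\subsection{Notation}
Groups are counted up to isomorphism, and $\log$ means $\log_p$. Implied constants, and the meaning of ``$n$ is large'', never depend on $p$; they may depend on parameters that have been explicitly fixed. A family of $p$-groups is \emph{negligible} if there is $c>0$ such that, for large $n$, it contains at most $p^{(\frac{2}{27}-c)n^3}$ groups of order $p^n$.

For a finite $p$-group $P$, put $P_1=P$ and $P_{i+1}=[P_i,P]P_i^p$. Thus $P_2=\Phi(P)$, and $P$ has $\Phi$-class two if and only if $P_3=1$. We write
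\[
V=P/P_2,\quad W=P_2/P_3,\quad d=\dim V,\quad h=\dim W,\quad m=\log|P_2|,\quad D=\binom{d+1}{2}.
\]
Since $md^2\leq\frac{4}{27}(d+m)^3$ and $md\leq\frac14(d+m)^2$, we have
\begin{equation}\label{eq:mD}
mD\leq\tfrac{2}{27}(d+m)^3+\tfrac18(d+m)^2 .
\end{equation}

Commutators and $p$-th powers induce an alternating bilinear map $V\times V\to W$ and a map $\pi\colon V\to W$. For a subspace $U\leq V$, let $W(U)$ be the span of the elements $[u,v]$ and $\pi u$ with $u,v\in U$. It is enough to let $u$ and $v$ run through a basis of $U$. We have $W(V)=W$, and so $h\leq D$.

\begin{dfn}
The \emph{Sims rank} $s=s(P)$ is the least dimension of a subspace $U\leq V$ such that $W(U)=W$.
\end{dfn}

Finally, put $r(P)=\dim H^2(P;\FF_p)$. There are at most $p^{jr(P)}$ central extensions of $P$ by an elementary abelian group of order $p^j$.

The arguments of this section follow those of Sims \cite{Sims}; see also \cite[Chapter 5]{BNV}. We give them in full because we need to know where equality can hold in his estimate.

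\subsection{Bounds for the number of relations}

\begin{lem}\label{lem:random}
Let $U\leq V$ and $W_0\leq W$ satisfy $W(U)+W_0=W$. Then there is $U'\leq U$ such that $W(U')+W_0=W$ and $\dim U'\leq\dim(W/W_0)+2$. In particular, $s\leq h+2$, and every $U_1\leq V$ satisfies
\begin{equation}\label{eq:block}
\dim W(U_1)\leq h-s+\dim U_1+2.
\end{equation}
\end{lem}

\begin{proof}
Put $c=\dim(W/W_0)$ and $t=c+2$. Let $U'$ be spanned by independent, uniformly random $u_1,\dots,u_t\in U$. Fix a nonzero linear form $\lambda$ on $W/W_0$. We claim that $\lambda$ vanishes on $W(U')$ with probability less than $2p^{1-t}$.

If the form $\omega=\lambda[\cdot,\cdot]$ is zero on $U$, then $\lambda\pi$ is a nonzero linear form on $U$ and the probability is $p^{-t}$. Otherwise the radical of $\omega$ has codimension at least $2$ in $U$. If $u_i$ is the first vector outside the radical, then all later vectors must lie in the hyperplane $u_i^\perp$. The probability is thus at most
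\[
p^{-2t}+\sum_{i=1}^tp^{-2(i-1)}p^{-(t-i)}<2p^{1-t}.
\]
As $2p^{1-t}p^c\leq1$, some choice of $U'$ works for all $\lambda$. The last two assertions follow by taking $U=V$, with $W_0=0$ and $W_0=W(U_1)$ respectively.
\end{proof}

Put $\theta(s)=\max\{0,\,s^2/4-2s\}$.

\begin{lem}\label{lem:relations}
Let $Q$ be a finite $p$-group with $d$ generators, Sims rank $s$ and $|\Phi(Q)|=p^q$.
\begin{enumerate}
\item If $Q=G/M$ with $M\leq Z_0(G)$, then $\log|G_3|\leq(s+1)q-\theta(s)$.
\item $r(Q)\leq D+sq-\theta(s)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$, $W$, $h$ refer to $Q$, and choose $U\leq V$ of dimension $s$ with $W(U)=W$. Put $L_i=G_i/G_{i+1}$, so that $L_1=V$. By Lemma \ref{lem:Lie}, we have $L_{i+1}=[L_i,U]+\pi L_i$ for $i\geq2$. The brackets and the map $\pi$ on $L_i$ factor through $Q_i/Q_{i+1}$. Hence
\[
\dim L_{i+1}\leq(s+1)\dim Q_i/Q_{i+1}\qquad(i\geq2).
\]
To prove (1) by summing over $i$, it remains to improve the case $i=2$ by $s^2/4-2s$ when $s>8$.

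Since $\lfloor s/2\rfloor-1\leq h$, Lemma \ref{lem:random} gives $U'\leq U$ such that $s'=\dim U'\leq\lfloor s/2\rfloor+1$ and $h'=\dim W(U')\geq\lfloor s/2\rfloor-1$. Write $U=U'\oplus U''$ and $W=W(U')\oplus W''$. By Lemma \ref{lem:Lie}(1),
\[
L_3=[W,U']+[W'',U'']+\pi W.
\]
Therefore $\dim L_3\leq(s+1)h-h'(s-s')$, and $h'(s-s')\geq(s-3)(s-2)/4\geq s^2/4-2s$.

For (2), let $G$ be the $p$-covering group of $Q$ (see the appendix). Then $r(Q)=\log|M|=\log|G_2|-q\leq D+\log|G_3|-q$.
\end{proof}

\begin{cor}\label{cor:crude}
If $Q$ has order at most $p^n$ and is generated by $a$ elements, then $r(Q)\leq an$. There are at most $p^{an^2}$ such groups of each order.
\end{cor}

\begin{proof}
We have $r(Q)\leq d^2+dq\leq an$. Now build $Q$ by successive central extensions with kernel of order $p$.
\end{proof}

\subsection{The extremal case of Sims's estimate}

\begin{prp}\label{prp:stable}
Fix $\delta>0$. The groups of order $p^n$ with $s\geq\delta n$ or $|d-2n/3|\geq\delta n$ form a negligible family.
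\end{prp}

\begin{proof}
It suffices to count the groups $P$ with given values of $d$, $h$ and $s$. We begin with $P/P_3$. It is determined by the elements $[x_i,x_k]$ and $\pi x_i$ of $W\cong\FF_p^h$, where $x_1,\dots,x_d$ is a basis of $V$. Divide the basis into $O(n^{1/3})$ blocks of size at most $b=\lceil n^{2/3}\rceil$. If $U_1$ is spanned by one or two blocks, then $\dim W(U_1)\leq h-s+2b+2$ by \eqref{eq:block}. There are $O(n^{2/3})$ such $U_1$, and at most $p^{n^2}$ choices for each $W(U_1)$. Choosing first these subspaces and then the $D$ elements, we find at most $p^{\frac12d^2(h-s)+O(n^{8/3})}$ possibilities for $P/P_3$.

The group $P$ is obtained from $P/P_3$ by $m-h$ central extensions with kernel of order $p$. The groups being extended have the same $d$ and $s$ as $P$, and their Frattini subgroups have orders $p^h,\dots,p^{m-1}$. By Lemma \ref{lem:relations}(2), the number of groups $P$ is at most $p^{\Xi(h)+O(n^{8/3})}$, where
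\[
\Xi(h)=\tfrac12d^2(m-s)+\tfrac12s(m^2-h^2)-\tfrac14s^2(m-h).
\]
As $h\geq s-2$, we have $\Xi(h)-\Xi(s)=-\frac14s(h-s)(2h+s)\leq O(n^2)$. If $m<s$, then $\Xi(s)\leq0$ and we are done. Otherwise write $d=xn$, $s=yn$ and $m-s=un$. Then $\Xi(s)=\Psi n^3$, where
\[
\Psi=\tfrac12u\bigl(x^2+yu+\tfrac32y^2\bigr),\qquad x+y+u=1,\quad 0\leq y\leq x,\quad u\geq0.
\]
For fixed $u$ with $0<u<1$, this is a strictly convex function of $y\in[0,(1-u)/2]$. Its values at the two endpoints are
\[
\tfrac12u(1-u)^2\leq\tfrac{2}{27}
\quad\text{and}\quad
\tfrac1{16}\bigl(4u(1-u)+u(1-u)^2\bigr)\leq\tfrac1{16}\bigl(1+\tfrac4{27}\bigr)<\tfrac2{27}.
\]
So $\Psi\leq2/27$, with equality only for $y=0$ and $x=2/3$. By compactness, $\Psi$ is bounded away from $2/27$ on the set where $y\geq\delta$ or $|x-2/3|\geq\delta$.
\end{proof}

\section{Groups of positive excess}\label{S:excess}

A \emph{based group} is a finite $p$-group $P$ with a generating sequence $x_1,\dots,x_d$ of minimal length. Isomorphisms of based groups are required to match the sequences. The next lemma is the key step of the paper. A related use of the centralizer of a few elements occurs in the study of capable groups \cite{Isaacs}.

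\begin{lem}\label{lem:key}
Fix integers $a\leq t\leq d$, $m$ and $g$. Consider based groups $(P,x_1,\dots,x_d)$ with $|\Phi(P)|=p^m$, each equipped with a subgroup $Z\leq Z_0(P)$. Put $\Phi=\Phi(P)$, $Y=Z(P)\cap\Phi$ and $H_j=\la x_1,\dots,x_j\ra Z$, and suppose that
\begin{enumerate}
\item[(i)] $\Phi\leq H_a$;
\item[(ii)] $|\Phi:C_\Phi(H_t)|\cdot|Y:Z_0(P)|\geq p^g$.
\end{enumerate}
Then each isomorphism type of $(H_a,Z,x_1,\dots,x_a)$ arises from at most $p^{mD-g\binom{d-t}{2}}$ such based groups.
\end{lem}

\begin{proof}
Fix $(H_a,Z,x_1,\dots,x_a)$. This determines $\Phi=\Phi(H_a)Z$. For $k>a$, the subgroup $H_{k-1}$ is normal of index $p$ in $H_k$. So $H_k$ is determined by $H_{k-1}$, the element $x_k^p$, and the automorphism of $H_{k-1}$ induced by $x_k$. This automorphism is trivial on $Z$ and sends $x_i$ to $x_i[x_i,x_k]$. Hence the based group $P$ is determined by the elements
\[
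x_k^p,\quad[x_i,x_k]\qquad(k>a,\ i<k)
\]
of $\Phi$. There are at most $D$ of them, and $\binom{d-t}{2}$ of them are commutators with $i>t$. First choose all the others, in at most $p^m$ ways each. This determines $H=H_t$ and, for every $k>t$, the automorphism $\alpha_k$ of $H$ induced by $x_k$. It suffices to show that at most $p^{m-g}$ values then remain for $c=[x_i,x_k]$, where $t<i<k$.

The element $c$ induces the known automorphism $[\alpha_i,\alpha_k]$ on $H$. Moreover, $x_i^{x_k}=x_ic$ gives
\[
(x_i^p)^{\alpha_k}=(x_ic)^p=x_i^p\,c^{\alpha_i^{p-1}}\cdots c^{\alpha_i}c,
\]
so the product $c^{\alpha_i^{p-1}}\cdots c^{\alpha_i}c$ is known too. The group $C=C_\Phi(H)$ is $\alpha_i$-invariant, and it is central in $\Phi$ by (i). Two possible values of $c$ therefore differ by an element of the kernel of the endomorphism
\[
N\colon C\to C,\qquad z\mapsto z^{\alpha_i^{p-1}}\cdots z^{\alpha_i}z .
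\]
Take any $P$ which satisfies (i) and (ii) and gives rise to the choices made so far. On its subgroup $Y\leq C$, the map $N$ is the $p$-th power map, with kernel $Z_0(P)$. Thus $|N(C)|\geq|Y:Z_0(P)|$, and $|\ker N|\leq p^{m-g}$ by (ii).
\end{proof}

We apply the lemma twice, first with $Z=Z_0(P)$ and then with $Z=1$.

\begin{prp}\label{prp:based}
There is an absolute constant $C_0$ with the following property. If $e\geq1$ and $d+m\leq n$, then there are at most $p^{(m-e)D+C_0e^2n}$ based groups $P$ with $d$ generators, $|\Phi(P)|=p^m$ and excess $e$. All of them satisfy $\log|P_3|\leq e(2e+1)$.
\end{prp}

\begin{proof}
Put $Z=Z_0(P)$ and $Q=P/Z$. The space $Q_2/Q_3$ has dimension at most $e$, so it is spanned by at most $e$ of the elements $[x_i,x_k]$ and $x_i^p$. These involve $a\leq2e$ of the generators. In particular $s(Q)\leq2e$, and the last assertion follows from Lemma \ref{lem:relations}(1).

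Move these $a$ generators to the front of the sequence. Lemma \ref{lem:Lie}(3), applied to $Q$, gives $\Phi\leq H_a$. As long as $C_\Phi(H_j)\neq Y$, one of the remaining generators fails to centralize $C_\Phi(H_j)$, and we move it to position $j+1$. Since $|\Phi:Y|\leq p^e$, we reach $C_\Phi(H_t)=Y$ for some $t\leq3e$. Now the hypotheses of Lemma \ref{lem:key} hold with $g=e$. There are $p^{O(en)}$ possibilities for $a$, $t$ and the reordering.

The group $H_a/Z$ has order $p^{a+e}\leq p^{3e}$. By Corollary \ref{cor:crude}, there are at most $p^{27e^3}$ possibilities for it, and each has at most $p^{9e^2m}$ central extensions by $Z\cong C_p^{m-e}$. There are at most $p^{an}$ choices for $x_1,\dots,x_a$ in $H_a$. So there are $p^{O(e^2n)}$ types $(H_a,Z,x_1,\dots,x_a)$. Finally, $D-\binom{d-t}{2}\leq(t+1)d$, whence
\[
mD-e\binom{d-t}{2}\leq(m-e)D+O(e^2n).\qedhere
\]
\end{proof}

\begin{prp}\label{prp:large}
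Fix $\epsilon$ with $0<\epsilon\leq1/10$. The groups of order $p^n$ and excess $e>\epsilon n$ form a negligible family.
\end{prp}

\begin{proof}
By Proposition \ref{prp:stable}, we may assume that $d\geq3n/5$ and $s\leq\epsilon n/40$, and we may fix $d$ and $s$. Put $Z=1$, $a=s$, $g=\lceil\epsilon n\rceil$ and $t=s+g$. By Lemma \ref{lem:Lie}(3), we can choose $x_1,\dots,x_d$ so that $\Phi\leq H_s$. Order $x_{s+1},\dots,x_d$ as in the previous proof. Then either $|\Phi:C_\Phi(H_t)|\geq p^g$, or $C_\Phi(H_t)=Y$. As $e\geq g$, condition (ii) of Lemma \ref{lem:key} holds in both cases.

By Corollary \ref{cor:crude}, there are at most $p^{sn^2+sn}$ types $(H_s,x_1,\dots,x_s)$. For large $n$ we have $\binom{d-t}{2}\geq n^2/20$. By Lemma \ref{lem:key} and \eqref{eq:mD}, the logarithm of the number of groups is at most
\[
\tfrac{2}{27}n^3+\tfrac{\epsilon}{40}n^3-\tfrac{\epsilon}{20}n^3+O(n^2).\qedhere
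\]
\end{proof}

\begin{cor}\label{cor:excess}
Fix $e_0\geq1$. For large $n$, the number of groups of order $p^n$ and excess at least $e_0$ is at most
\[
p^{\frac{2}{27}n^3+(\frac18-\frac{e_0}{5})n^2+O(n)}.
\]
\end{cor}

\begin{proof}
Choose $\epsilon\leq1/10$ such that $(C_0+\frac29)\epsilon\leq\frac1{45}$. If $e\leq\epsilon n$, then \eqref{eq:mD} gives
\begin{align*}
(m-e)D+C_0e^2n&\leq\tfrac2{27}(n-e)^3+\tfrac18n^2+C_0e^2n\\
&\leq\tfrac2{27}n^3+\tfrac18n^2-\tfrac29en^2+(C_0+\tfrac29)e^2n
\leq\tfrac2{27}n^3+\tfrac18n^2-\tfrac15en^2 .
\end{align*}
Sum the bound of Proposition \ref{prp:based} over $d$ and over $e_0\leq e\leq\epsilon n$, and use Proposition \ref{prp:large} for the larger values of $e$.
\end{proof}

\section{\texorpdfstring{Groups of $\Phi$-class two}{Groups of Phi-class two}}\label{S:two}

Let $V=\FF_p^d$ and $E=H^2(V;\FF_p)$, so that $\dim E=D$. As a $\GL(V)$-module, $E$ is $\Lambda^2V^*\oplus V^*$ if $p$ is odd and $S^2V^*$ if $p=2$. In both cases it has $\Lambda^2V^*$ as a quotient.

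Let $f_2(d,m)$ be the number of groups $P$ of $\Phi$-class two with $d$ generators and $|\Phi(P)|=p^m$. Such a group is a central extension of $V$ by $\Phi(P)$. Its extension class is an injective linear map $\Phi(P)^*\to E$, whose image is
\[
X=\ker\bigl(E\to H^2(P;\FF_p)\bigr).
\]
In this way the groups correspond bijectively to the orbits of $\GL(V)$ on the $m$-dimensional subspaces of $E$, and the image of $\Aut(P)$ in $\GL(V)$ stabilizes $X$. This is Higman's parametrization \cite{Higman}. As in \cite{Martin}, \cite{HM} and \cite{EO}, we count the orbits by counting fixed subspaces.

For $g\in\GL(V)$, let $\nu(g)$ be the least rank of $g-\lambda$ on $V^*$ for $\lambda\in\FF_p$. Let $\rho(g)$ be the least rank of $g-\mu$ on $E\otimes\ol{\FF}_p$ for $\mu\in\ol{\FF}_p$.

\begin{lem}\label{lem:fixed}
Let $g\in\GL(V)$ and $j\geq1$.
\begin{enumerate}
\item If $\nu(g)>4(j-1)$, then $\rho(g)\geq j(d-2j)$.
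\item At most $p^{m^2+m(D-\rho(g))}$ injective linear maps $\FF_p^m\to E$ have $g$-invariant image.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $i<j$ and that $v_1,gv_1,\dots,v_i,gv_i\in V^*$ are linearly independent, with span $A$. Let $B$ be a complement to $A$. If no further pair $v,gv$ can be added, then $gv\in A+\la v\ra$ for all $v\in B$. So $(g-\lambda)B\leq A$ for some $\lambda\in\FF_p$, and $\nu(g)\leq4i$, a contradiction. We may therefore take $i=j$.

Let $B'$ be a complement to $g^{-1}A$ in $V^*$, and extend scalars to $\ol{\FF}_p$. For $w_1,\dots,w_j\in B'$, the image of $(g-\mu)\sum v_i\wedge w_i$ in $\Lambda^2(V^*/\la v_1,\dots,v_j\ra)$ is $\sum gv_i\wedge gw_i$. Since $gB'\cap A=0$, this vanishes only if all $w_i$ do. So $g-\mu$ has rank at least $j(d-2j)$ on $\Lambda^2V^*$, and hence on $E$.

(2) Such a map $\iota$ satisfies $g\iota=\iota T$ for one of at most $p^{m^2}$ matrices $T$. Fix $T$ and make it triangular over $\ol{\FF}_p$. Each column of $\iota$ is then determined by the preceding ones modulo an eigenspace of $g$. So the solutions form a space of dimension at most $m(D-\rho(g))$.
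\end{proof}

We call the pair $(d,m)$ \emph{balanced} if $0.65\leq d/(d+m)\leq0.68$.

\begin{prp}\label{prp:two}
Let $(d,m)$ be balanced and let $n=d+m$ be large.
\begin{enumerate}
\item $f_2(d,m)=\bigl(1+O(p^{-m})\bigr)\kappa_p^{-2}p^{\phi(d,m)}$.
\item For all but at most $p^{-0.104n^2}f_2(d,m)$ of these groups $P$, the group $\Aut(P)$ is a $p$-group and $C_p\wr C_p$ is not a quotient of $P$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $\sigma$ be the sum, over all $g\neq1$, of the proportion of $m$-dimensional subspaces of $E$ that are fixed by $g$. Since $\kappa_p>1/4$, more than a quarter of the linear maps $\FF_p^m\to E$ are injective. By Lemma \ref{lem:fixed}(2), the contribution of $g$ is at most $4p^{m^2-m\rho(g)}$.

Every $g\neq1$ has $\rho(g)\geq d-2$. For non-scalar $g$ this is Lemma \ref{lem:fixed}(1). A scalar $g\neq1$ exists only for odd $p$, and it has different eigenvalues on the two summands of $E$. At most $p^{24d+1}$ elements have $\nu(g)\leq12$, and the others have $\rho(g)\geq4(d-8)$. Therefore
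\[
\sigma\leq p^{m^2-md+O(n)}+p^{d^2+m^2-4md+O(n)}\leq p^{-0.105n^2+O(n)},
\]
because $m(d-m)\geq0.105n^2$ and $4md-d^2-m^2\geq0.3n^2$ for balanced pairs.

Let $\beta$ be the number of $m$-dimensional subspaces of $E$ divided by $|\GL(V)|$. Then
\[
\beta=p^{\phi(d,m)}\,\frac{\prod_{i=D-m+1}^D(1-p^{-i})}{\prod_{i=1}^m(1-p^{-i})\prod_{i=1}^d(1-p^{-i})}
=\bigl(1+O(p^{-m})\bigr)\kappa_p^{-2}p^{\phi(d,m)}.
\]
The orbit-counting lemma gives $f_2(d,m)=(1+\sigma)\beta$, and this proves (1).

If a stabilizer has order $k\geq2$, then $k\leq2(k-1)$. Hence at most $2\sigma\beta$ orbits are not regular. If $P$ corresponds to a regular orbit, then $\Aut(P)$ acts trivially on $P/\Phi(P)$, so it is a $p$-group.

For odd $p$, the group $C_p\wr C_p$ has class $p>2$ and is not a quotient of $P$. Let $p=2$. The extension class of $C_2\wr C_2\cong D_8$ is a product of two independent linear forms. So if $P$ maps onto $D_8$, then $X$ contains one of at most $2^{2d}$ specified nonzero vectors. This happens for a proportion at most $2^{2d+m-D}$ of the subspaces, and hence for at most $2^{2d+m-D}\beta$ regular orbits. As $D\geq0.2n^2$, part (2) follows.
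\end{proof}

\section{The typical $p$-group}\label{S:main}

We can now count the groups of order $p^n$. By Proposition \ref{prp:stable}, those with $d$ outside the range
\begin{equation}\label{eq:range}
0.66n\leq d\leq0.67n
\end{equation}
form a negligible family.

\begin{thmE}
Let $p$ be a prime and let $n\geq n_0$.
\begin{enumerate}
\item At most $p^{-\frac29n^2+O(n)}f(p^n)$ groups of order $p^n$ do not have $\Phi$-class two.
\item $f(p^n)=\bigl(1+O(p^{-n/4})\bigr)\,\gamma_n\,\kappa_p^{-2}\,p^{\phi_n}$.
\end{enumerate}
In particular, $f(p^n)=p^{\frac{2}{27}n^3-\frac49n^2+O(n)}$.
\end{thmE}

\begin{proof}
For $d+m=n$, a direct calculation gives
\[
\phi(d+1,m-1)-\phi(d,m)=\tfrac12(d+3)(2n-3d-4)+3.
\]
Hence, for large $n$, the maximum of $\phi(d,n-d)$ is $\phi_n$, and $\phi_n=\frac2{27}n^3-\frac49n^2+O(n)$. If $n\equiv2\pmod3$, then one other value of $d$ gives $\phi_n-3$. All remaining values of $d$ give at most $\phi_n-0.3n$. By Proposition \ref{prp:two}(1), the number of groups of order $p^n$ and $\Phi$-class two that satisfy \eqref{eq:range} is
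\[
\bigl(1+O(p^{-n/4})\bigr)\gamma_n\kappa_p^{-2}p^{\phi_n}.
\]
Both parts of the theorem will follow once we show that there are at most
\begin{equation}\label{eq:target}
p^{\frac2{27}n^3-\frac23n^2+O(n)}
\end{equation}
groups of order $p^n$ and excess $e\geq1$. For $e\geq4$ this is Corollary \ref{cor:excess}, because $\frac18-\frac45<-\frac23$.

Let $P$ have excess $e\in\{1,2,3\}$ and satisfy \eqref{eq:range}. Let $K$ be generated by $P_3$ and by $e$ elements which generate $\Phi(P)$ modulo $Z_0(P)$. Then $K\unlhd P$, and $|K|=p^k$ with $k\leq24$ by Proposition \ref{prp:based}. Let $Z_1$ be a complement to $K\cap Z_0(P)$ in $Z_0(P)$. Then $\Phi(P)=K\times Z_1$, and so $P$ is the fibre product of $P/K$ and $P/Z_1$ over $V$.

The group $P/K$ has $\Phi$-class two, and $(d,m-k)$ is balanced for large $n$. So there are at most $p^{\phi(d,m-k)+O(1)}$ possibilities for $P/K$. For each of them, fix a basis of its Frattini quotient. The fibre product is then determined by the group $P/Z_1$, based by lifts of that basis. The Frattini subgroup of $P/Z_1$ is the isomorphic image of $K$. Since $K\unlhd P$ and $K\cap Z_1=1$, the subgroup $Z_0(P/Z_1)$ is the image of $K\cap Z_0(P)$. Thus $P/Z_1$ has excess $e$, and Proposition \ref{prp:based} leaves at most $p^{(k-e)D+O(n)}$ possibilities for it. The logarithm of the number of groups $P$ with given $d$, $e$ and $k$ is therefore at most
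\[
\phi(d,m-k)+(k-1)D+O(n)=\phi(d,m-1)+O(n)\leq\phi_{n-1}+O(n).
\]
As $\phi_{n-1}=\frac2{27}n^3-\frac23n^2+O(n)$, this proves \eqref{eq:target}.
\end{proof}

To pass to fusion systems we use two results of \cite{DGPS}. Let $\CF$ be a saturated fusion system on a finite $p$-group $S$, with focal subgroup $[S,\CF]$. By Yoshida's theorem \cite[Theorem Y]{DGPS}, if $C_p\wr C_p$ is not a quotient of $S$, then $[S,\CF]=[S,N_\CF(S)]$. By Tate's theorem \cite[Theorem T and Corollary 1.2]{DGPS}, if $[S,\CF]=[S,S]$, then $\CF=\CF_S(S)$.

\begin{thmF}
There is an integer $n_0$ such that, for every prime $p$ and every $n\geq n_0$, all but at most $p^{-n^2/10}f(p^n)$ of the groups $S$ of order $p^n$ have the following properties.
\begin{enumerate}
\item $S$ has $\Phi$-class two.
\item $\Aut(S)$ is a $p$-group.
\item The only saturated fusion system on $S$ is $\CF_S(S)$.
\end{enumerate}
\end{thmF}

\begin{proof}
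By Theorem E and Propositions \ref{prp:stable} and \ref{prp:two}(2), all but at most $p^{-n^2/10}f(p^n)$ of the groups $S$ satisfy \eqref{eq:range}, (1) and (2), and do not map onto $C_p\wr C_p$. Let $\CF$ be a saturated fusion system on such a group. Since $\Inn(S)$ is a Sylow $p$-subgroup of $\Aut_\CF(S)$, part (2) gives $\Aut_\CF(S)=\Inn(S)$. Hence $N_\CF(S)=\CF_S(S)$. Yoshida's theorem yields $[S,\CF]=[S,S]$, and Tate's theorem yields $\CF=\CF_S(S)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:blocks}]
The fusion system of a finite group on a Sylow $p$-subgroup, and that of a block on a defect group, are saturated \cite[Parts I and IV]{AKO}. If the former is trivial, the group is $p$-nilpotent by Frobenius's theorem. If the latter is trivial, the block is nilpotent by definition.
\end{proof}

\begin{rmk}
Henn and Priddy \cite{HP} use the fact that, for their way of counting, the elements of order $p$ are almost always central. This fails when one counts by order. Let $p$ be odd and let $S$ be as in the proof of Theorem F. The $p$-th power map $S/\Phi(S)\to\Phi(S)$ is linear and $d>m$, so some $x\notin\Phi(S)$ has order $p$. If $x$ were central, then $\la x\ra$ would be a direct factor of $S$, contrary to (2).
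\end{rmk}

\section{The typical finite group}\label{S:all}

In this section $p=2$. We need to know that automorphisms of odd order are small outside a set of $2$-groups much thinner than the exceptional set in Theorem F.

\begin{lem}\label{lem:rigid}
For every $C>0$ there is an integer $b$ with the following property. For large $n$, all but at most $2^{\frac2{27}n^3-Cn^2}$ of the groups $R$ of order $2^n$ satisfy $|R:C_R(\alpha)|\leq2^b$ for every $\alpha\in\Aut(R)$ of odd order.
\end{lem}

\begin{proof}
By Proposition \ref{prp:stable} and Corollary \ref{cor:excess}, we may assume that \eqref{eq:range} holds and that the excess of $R$ is bounded in terms of $C$. By Proposition \ref{prp:based}, we have $|R_3|\leq2^u$, with $u$ depending only on $C$. By Corollary \ref{cor:crude}, at most $2^{un^2}$ of these groups have a given quotient $R/R_3$. This quotient is described by a subspace $X\leq E$ of dimension $h$, where $m-u\leq h\leq m$.

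Fix an integer $j$. Call $X$ \emph{bad} if it is invariant under some $g\in\GL(V)$ with $\rk(g-1)>4j$ on $V^*$ or with $\dim[X,g]\geq j$. We count the bad subspaces belonging to a given $g$, for large $n$.

If $\rk(g-1)>4j$, then $\nu(g)>4j$ because $p=2$. By Lemma \ref{lem:fixed}, the element $g$ fixes at most $2^{h^2+hD-hj(d-2j)}$ subspaces. If $\rk(g-1)\leq4j$, then $[E,g]\leq[V^*,g]\cdot V^*$ has dimension at most $4jd$. In this case a bad subspace has a basis with $j$ vectors in $[E,g]$, so there are at most $2^{4j^2d+(h-j)D}$ of them. We have $h(d-2j)\geq n^2/5$ and $D\geq n^2/5$. Summing over $g$, $d$ and $h$ and using \eqref{eq:mD}, we find at most $2^{\frac2{27}n^3+3n^2-jn^2/5}$ bad subspaces. We choose $j$ with $j/5\geq C+u+4$ and discard the corresponding groups $R$.

Now suppose that $X$ is not bad, and let $\alpha\in\Aut(R)$ have odd order. Since $X\cong(R_2/R_3)^*$ as an $\la\alpha\ra$-module, coprime action gives $|R:C_R(\alpha)|\leq2^{4j+j+u}$.
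\end{proof}

Pyber's theorem \cite{Pyber} provides an absolute constant $c$ with the following property. If $N=\prod_\ell\ell^{g_\ell}$ and $\mu=\max_\ell g_\ell$, then there are at most $N^{c\mu}$ groups of order $N$ with prescribed isomorphism types of Sylow subgroups.

\begin{thmG}
For all sufficiently large $k$, the number of groups whose order is less than $2^{k+1}$ and different from $2^k$ is at most $2^{-k^2/5}f(2^k)$. Hence, as $N\to\infty$, the proportion of groups of order at most $N$ that are $2$-groups of $\Phi$-class two and of order $2^{\lfloor\log_2N\rfloor}$ tends to $1$.
\end{thmG}

\begin{proof}
The second assertion follows from the first and Theorem E(1). Since $\frac23-\frac49>\frac15$, it suffices by Theorem E to show that there are at most
\begin{equation}\label{eq:goal}
2^{\frac2{27}k^3-\frac23k^2+O(k)}
\end{equation}
groups $G$ of order $2^aw<2^{k+1}$, where $w$ is odd and $2^aw\neq2^k$. Note that $a\leq k-1$.

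Write $w=2^j=\prod_\ell\ell^{g_\ell}$, with $j$ real. By Theorem E and Corollary \ref{cor:crude}, we have $f(\ell^g)\leq\ell^{\frac2{27}g^3+O(g^2)}$ for all primes $\ell$ and all $g$. As $(\log_2\ell)^2>2$ for odd $\ell$, we have $\sum_\ell g_\ell^3\log_2\ell\leq j^3/2$. So Pyber's theorem gives
\[
\log_2f(2^aw)\leq\tfrac2{27}\bigl((k+1-j)^3+\tfrac12j^3\bigr)+O(k^2).
\]
The expression in brackets is convex in $j$ on $[0,k+1]$. Hence there is an absolute constant $j_0$ such that, for large $k$, the right side is at most $\frac2{27}k^3-k^2$ whenever $j\geq j_0$. There are fewer than $2^{k+1}$ orders to consider, so we may assume that $w<2^{j_0}$. From now on, ``bounded'' means bounded by an absolute constant.

The subgroup $R=O_2(G)$ has bounded index, at most $w!$. The group $G$ is determined by $R$, the quotient $G/R$, a bounded number of automorphisms of $R$ and a factor set. So each $R$ arises from at most $2^{C_1k^2}$ groups $G$, for an absolute constant $C_1$. We may therefore assume that $|R|\geq2^{k/2}$, and that $R$ is not among the exceptions in Lemma \ref{lem:rigid} for $C=4(C_1+1)$. Indeed, the groups $G$ so discarded number at most $2^{\frac2{27}k^3-k^2+O(k)}$.

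We claim that $K=O^2(G)$ now has bounded order. Choose a bounded number of elements $g_i$ of odd order which generate $KR$ modulo $R$. Each $C_R(g_i)$ has bounded index in $G$. Hence so does the largest normal subgroup $R_0$ of $G$ contained in all of them. The normal subgroup $C_G(R_0)$ contains every $g_i$, so $G/C_G(R_0)$ is a $2$-group and $K\leq C_G(R_0)$. Thus $|K:Z(K)|$ is bounded, and $|K'|$ is bounded by Schur's theorem. Moreover, $K=O^2(K)$ implies that $|K:K'|$ divides $w$. This proves the claim.

Let $S$ be a Sylow $2$-subgroup of $G$, so that $G=KS$. Then $G$ is determined by $S$, $K$, the homomorphism $S\to\Aut(K)$, and the subgroup $S\cap K$ of $S$ together with its embedding in $K$. As $|K|$ is bounded, each $S$ arises from at most $2^{O(k)}$ groups $G$. Finally, by Theorem E,
\[
\sum_{a\leq k-1}f(2^a)\leq2^{\frac2{27}k^3-\frac23k^2+O(k)},
\]
and \eqref{eq:goal} follows.
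\end{proof}

\appendix
\section{The lower exponent-$p$ central series}

We gather here the standard facts used in Sections \ref{S:Sims} and \ref{S:excess}; for background see \cite[Chapter VIII]{HB} and \cite{BNV}.

Let $Q$ be a finite $p$-group, and write $Q=F/R$ with $F$ free of the least possible rank, so that $R\leq[F,F]F^p$. The \emph{$p$-covering group} of $Q$ is the finite $p$-group $G=F/[R,F]R^p$. Its subgroup $M=R/[R,F]R^p$ lies in $Z_0(G)$, and $G/M=Q$. By the five-term exact sequence, $M$ is dual to $H^2(Q;\FF_p)$. Hence $|M|=p^{r(Q)}$.

Now let $G$ be any finite $p$-group and put $L_i=G_i/G_{i+1}$. We have $[G_i,G_j]\leq G_{i+j}$, and commutation makes $\bigoplus_iL_i$ a graded Lie algebra over $\FF_p$. The $p$-th power map induces maps $\pi\colon L_i\to L_{i+1}$. They are linear for $i\geq2$, and on $L_1$ we have $\pi(x+y)=\pi x+\pi y+\binom p2[y,x]$. The space $L_{i+1}$ is spanned by $[L_i,L_1]$ and $\pi L_i$. For $a\in G_i$ and $b\in G_j$ we have
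\[
[a^p,b]=[a,b]^{a^{p-1}}\cdots[a,b]^a[a,b]\equiv[a,b]^p[a,b,a]^{\binom p2}\pmod{G_{i+j+2}}.
\]
So for $x\in L_i$ and $y\in L_j$,
\begin{equation}\label{eq:power}
[\pi x,y]=\begin{cases}\pi[x,y]+\binom p2[[x,y],x]&\text{if $i=1$,}\\ \pi[x,y]&\text{if $i\geq2$.}\end{cases}
\end{equation}

Let $M\leq Z_0(G)$ and $Q=G/M$, and let $M_i$ be the image of $M\cap G_i$ in $L_i$. Then $L_i/M_i=Q_i/Q_{i+1}$. Also $\pi M_i=0$ and $[M_i,L_j]=0$ for all $j$. The following lemma is a version of the generation argument in \cite{Sims}.

\begin{lem}\label{lem:Lie}
Let $U\leq L_1$, and put $N_{i+1}=[L_i,U]+\pi L_i$ for $i\geq2$.
\begin{enumerate}
\item $[W(U),L_j]\leq N_{j+2}$ for all $j\geq1$.
\item If $L_2=W(U)+M_2$, then $L_{i+1}=N_{i+1}$ for all $i\geq2$.
\item If $L_2=W(U)$, and $H\leq G$ has image $U$ in $L_1$, then $\Phi(G)\leq H$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u,v\in U$ and $y\in L_j$. Then $[[u,v],y]\in[L_{j+1},U]$ by the Jacobi identity, and $[\pi u,y]\in N_{j+2}$ by \eqref{eq:power}. This proves (1).

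Under the hypothesis of (2), part (1) gives $[L_2,L_j]\leq N_{j+2}$ for all $j$. In particular $L_3=N_3$. Suppose that $i\geq3$ and $L_i=N_i$. For $y\in L_{i-1}$, $u\in U$ and $x\in L_1$, both
\[
[[y,u],x]=[[y,x],u]+[y,[u,x]]\quad\text{and}\quad[\pi y,x]=\pi[y,x]
\]
lie in $N_{i+1}$. Hence $L_{i+1}=N_{i+1}$.

For (3), apply (2) with $M=1$. By induction, $H\cap G_i$ maps onto $L_i$ for every $i\geq2$. Therefore $G_2\leq H$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKO} M. Aschbacher, R. Kessar and B. Oliver, \emph{Fusion systems in algebra and topology}, London Math. Soc. Lecture Note Ser. 391, Cambridge University Press, 2011.

\bibitem{BEO} H. U. Besche, B. Eick and E. A. O'Brien, \emph{A millennium project: constructing small groups}, Internat. J. Algebra Comput. 12 (2002), 623--644.

\bibitem{BNV} S. R. Blackburn, P. M. Neumann and G. Venkataraman, \emph{Enumeration of finite groups}, Cambridge Tracts in Math. 173, Cambridge University Press, 2007.

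\bibitem{DGPS} A. D\'iaz, A. Glesser, S. Park and R. Stancu, \emph{Tate's and Yoshida's theorems on control of transfer for fusion systems}, J. London Math. Soc. (2) 84 (2011), 475--494; arXiv:1002.4343.

\bibitem{EO} B. Eick and E. A. O'Brien, \emph{Enumerating $p$-groups}, J. Austral. Math. Soc. Ser. A 67 (1999), 191--205.

\bibitem{HM} G. T. Helleloid and U. Martin, \emph{The automorphism group of a finite $p$-group is almost always a $p$-group}, J. Algebra 312 (2007), 294--329.

\bibitem{HP} H.-W. Henn and S. Priddy, \emph{$p$-nilpotence, classifying space indecomposability, and other properties of almost all finite groups}, Comment. Math. Helv. 69 (1994), 335--350.

\bibitem{Higman} G. Higman, \emph{Enumerating $p$-groups. I: Inequalities}, Proc. London Math. Soc. (3) 10 (1960), 24--30.

\bibitem{HB} B. Huppert and N. Blackburn, \emph{Finite groups II}, Springer, 1982.

\bibitem{Isaacs} I. M. Isaacs, \emph{Derived subgroups and centers of capable groups}, Proc. Amer. Math. Soc. 129 (2001), 2853--2859.

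\bibitem{Mann} A. Mann, \emph{Some questions about $p$-groups}, J. Austral. Math. Soc. Ser. A 67 (1999), 356--379.

\bibitem{Martin} U. Martin, \emph{Almost all $p$-groups have automorphism group a $p$-group}, Bull. Amer. Math. Soc. (N.S.) 15 (1986), 78--82.

\bibitem{Pyber} L. Pyber, \emph{Enumerating finite groups of given order}, Ann. of Math. (2) 137 (1993), 203--220.

\bibitem{Sims} C. C. Sims, \emph{Enumerating $p$-groups}, Proc. London Math. Soc. (3) 15 (1965), 151--166.

\bibitem{Thevenaz} J. Th\'evenaz, \emph{Most finite groups are $p$-nilpotent}, Exposition. Math. 11 (1993), 359--363.

\end{thebibliography}

\end{document}
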